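\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\V}{\mathcal{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KM}{\mathrm{K}}
\newcommand{\rr}{\mathrm{rr}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\title{\textbf{Kato and Kuzumaki's property $C_1^{n-1}$ and a local-global principle for norms over Laurent series fields in $n$ variables}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\small
\textbf{Abstract.} Let $k$ be an algebraically closed field of characteristic $0$ and let $K$ be a finite extension of $k((x_1,\dots,x_n))$. We prove that the Milnor $K$-group of $K$ in degree $n-1$ is generated by norms from the closed points of any hypersurface of degree $d$ in $\mathbb{P}^s_K$ with $d\leq s$. This is the property $C_1^{n-1}$ conjectured by Kato and Kuzumaki. The same holds for smooth projective rationally connected varieties, and there are similar statements over function fields over henselian local domains. The proof rests on a local-global principle for norm groups, which is valid for all varieties and all residue fields, away from the residue characteristic.\\

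\textbf{MSC classes:} 12G05, 12J10, 13J15, 14G05, 14G27, 14M22, 19D45.\\

\textbf{Keywords:} Kato-Kuzumaki conjecture, Milnor $K$-theory, Bloch-Kato conjecture, Laurent series fields in several variables, valuations, local-global principle, rationally connected varieties.
\normalsize

\section{Introduction}

Let $K$ be a field, $q$ a non-negative integer and $\KM_q(K)$ the $q$-th Milnor $K$-group of $K$. The $q$-th norm group of a $K$-scheme of finite type $Z$ is:
$$N_q(Z/K):=\sum_{L} N_{L/K}\left(\KM_q(L)\right)\subseteq \KM_q(K),$$
where $L$ runs over the finite extensions of $K$ such that $Z(L)\neq\emptyset$. The field $K$ is said to have property $C_i^q$ if $N_q(Z/K')=\KM_q(K')$ whenever $K'$ is a finite extension of $K$ and $Z\subseteq\mathbb{P}^s_{K'}$ is a hypersurface of degree $d$ with $d^i\leq s$. In 1986, Kato and Kuzumaki conjectured that $K$ is $C_i^q$ exactly when its cohomological dimension is at most $i+q$ (\cite{kk}). Merkurjev (\cite{merk}) and Colliot-Thélène and Madore (\cite{ctm}) constructed counterexamples by means of infinite towers of function fields, but the question remains for the fields of usual arithmetic geometry.\\

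The case $i=0$ follows from the Bloch-Kato conjecture, now a theorem of Rost and Voevodsky (\cite{voe}). For $i=1$, Wittenberg proved that $p$-adic fields and totally imaginary number fields are $C_1^1$, and that the iterated Laurent series field $\mathbb{C}((t_1))\cdots((t_n))$ is $C_1^{n-1}$ (\cite{witt}). Izquierdo established the whole conjecture for function fields of complex varieties and for $\mathbb{C}(y_1,\dots,y_m)((t))$ (\cite{izq}). Gambardella and Shaw studied how variants of the properties $C_i^q$ behave in field extensions (\cite{gsh}). More recently, Gambardella and Kartas proved the conjecture for $\mathbb{C}(y_1,\dots,y_m)((t_1))\cdots((t_n))$. They also introduced the analogue of $C_1^q$ for rationally connected varieties, and showed that in characteristic $0$ it passes from $k$ to $k((t))$, with $q$ increased by one (\cite{gk}).\\

The results on Laurent series just mentioned use one henselian valuation at a time. For $n\geq 2$, this method does not apply to the fraction field $\mathbb{C}((x_1,\dots,x_n))$ of $\mathbb{C}[[x_1,\dots,x_n]]$. One has to consider all the valuations centered at the closed point, and local-global principles with respect to valuations can fail over such fields, even for norm equations (\cite{cps}). As far as we know, property $C_1^1$ was open for $\mathbb{C}((x_1,x_2))$. In this article we prove the case $i=1$ of the conjecture for Laurent series fields in any number of variables.

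\subsection*{Organization of the article and main results}

Section \ref{secsupp} introduces the support of a symbol, which is a set of valuations. We show that, modulo any integer, the group $\KM_{n-1}$ of an $n$-dimensional field of the above kind is generated by symbols with arbitrarily small support (theorem \ref{decomp}). This plays the role of a partition of unity.\\

In section \ref{seclg} we combine this with the proper base change theorem and the Bloch-Kato conjecture, and we obtain:

\begin{thmx}\label{A} \emph{(Theorem \ref{lg} and remark \ref{abh})}\\
Let $R$ be a noetherian henselian local domain which is not a field, and let $p$ be the characteristic exponent of its residue field. Let $K$ be an extension of finite transcendence degree $e$ of the fraction field of $R$, and set $n=\dim R+e$. Let $Z$ be a $K$-scheme of finite type which has a zero-cycle of degree $1$ over the henselization of $K$ at each valuation dominating $R$. Then $\KM_q(K)/N_q(Z/K)$ is killed by a power of $p$ for every $q\geq n-1$.
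\end{thmx}

For curves over complete discretely valued fields and $q=1$, statements of this kind are accessible by the patching methods of Harbater, Hartmann and Krashen (\cite{hhk}). We do not use patching, and $n$ is arbitrary.\\

Section \ref{seckk} deals with the properties $C_i^q$. Given a symbol and a hypersurface of small degree, we construct a finite extension over which the hypersurface has points everywhere locally and from which the symbol is a norm, modulo a given integer. This leads to an abstract result (theorem \ref{abs}), whose main consequence is:

\begin{thmx}\label{B} \emph{(Theorem \ref{thloc})}\\
Let $k$ be an algebraically closed field of characteristic $0$ and let $K$ be a finite extension of $k((x_1,\dots,x_n))$, with $n\geq 1$. Then $K$ has property $C_1^{n-1}$. Moreover, $N_{n-1}(Z/K)=\KM_{n-1}(K)$ for every smooth projective rationally connected $K$-variety $Z$.
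\end{thmx}

The degree $n-1$ cannot be lowered (remark \ref{sharp}). Theorem \ref{B} is a special case of the following statement, in which singular rings, function fields and larger residue fields are allowed:

\begin{thmx}\label{C} \emph{(Theorem \ref{thloc})}\\
Let $R$, $K$ and $n$ be as in theorem \ref{A}. Assume that the residue field of $R$ has finite transcendence degree $m$ over an algebraically closed field of characteristic $0$. Then $K$ has property $C_i^q$ whenever $i+q\geq n+m$ and $q\geq n-1$.
\end{thmx}

We also settle the case $i=1$ for all fields built from $k$ by alternating function fields and Laurent series in several variables (theorem \ref{thtower}). The properties $C_i^q$ with $q\leq n-2$ are not treated here.

\subsection*{Some general notations}

\begin{itemize}
\item[$\bullet$] Valuations have arbitrary rank, are written additively, and are identified when they have the same ring. For a valuation $v$ of $K$, we write $\mathcal{O}_v$, $\kappa(v)$ and $K_v^h$ for its ring, its residue field and the henselization of $K$. The rational rank of its value group is $\rr(v)$. The notation $f\equiv_v g$ means that $v(f/g-1)>0$.
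\item[$\bullet$] If $\gamma$ and $\gamma'>0$ belong to an ordered abelian group, we set $[\gamma:\gamma']:=\sup\{\rho\in\Q \mid \rho\gamma'\leq\gamma\}\in[-\infty,+\infty]$.
\item[$\bullet$] If $U$ is a subgroup of $K^{\times}$, the vector space $U_{\Q}:=U\otimes\Q$ is written multiplicatively. Valuations of $K$ induce linear maps on it.
\item[$\bullet$] Rationally connected varieties are understood to be geometrically integral and geometrically rationally connected. We refer to chapter 7 of \cite{gsz} for norms in Milnor $K$-theory.
\end{itemize}

\section{Symbols with small support}\label{secsupp}

In this section and the next one, we fix a local domain $R$ with maximal ideal $\m\neq 0$, a field $K$ containing $R$ and an integer $n\geq 1$. We denote by $\V$ the set of valuations of $K$ whose ring dominates $R$, and we assume:
\begin{itemize}
\item[(H1)] The ring $R$ is henselian and $\m$ is the radical of a finitely generated ideal.
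\item[(H2)] One has $\rr(v)\leq n$ for every $v\in\V$.
\end{itemize}
These assumptions are preserved when $K$ is replaced by an algebraic extension.

\begin{remark}\label{abh}
Let $R$ be a noetherian local domain with residue field $k$ and let $K$ have transcendence degree $e$ over its fraction field. Abhyankar's inequality (\cite{abh}) states that, for $v\in\V$:
\begin{equation}\label{abhineq}
\rr(v)+\mathrm{trdeg}(\kappa(v)/k)\leq \dim R+e.
\end{equation}
Hence (H1) and (H2) hold in the situation of theorem \ref{A}.
\end{remark}

\subsection{Spaces of valuations}

We endow the set of all valuations of a field with the patch topology, that is, the coarsest topology for which all the sets $\{v \mid v(f)>0\}$ are both open and closed. This space is compact by Tychonoff's theorem, and $\V$ is closed in it. The first part of the next lemma is a weak form of the theorem of Bieri and Groves (\cite{bg}).

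\begin{lemma}\label{generic}
Let $D\geq 0$ and let $U$ be a finitely generated subgroup of $K^{\times}$ of rank at least $D$.
\begin{itemize}
\item[(i)] Let $\mathcal{W}$ be a compact set of valuations of $K$, all of rational rank at most $D$. There is a finite set $\mathcal{S}$ of subspaces of codimension $D$ of $U_{\Q}$ such that each $v\in\mathcal{W}$ vanishes on some $S\in\mathcal{S}$.
\item[(ii)] Let $\mathcal{S}$ be any finite set of subspaces of codimension $D$ of $U_{\Q}$, let $a_1,\dots,a_D\in U$ and let $\nu\geq 1$. There are $g_1,\dots,g_D\in U$ such that $(a_1g_1^{\nu},\dots,a_Dg_D^{\nu})$ is a basis of $U_{\Q}/S$ for every $S\in\mathcal{S}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Each $v\in\mathcal{W}$ vanishes on some subspace of codimension $D$, and vanishing on a given subspace is an open condition on $v$.

(ii) The product over $S\in\mathcal{S}$ of the determinants in $U_{\Q}/S$ is a non-zero polynomial function on $(U_{\Q})^D$. It cannot vanish on a whole translate of a lattice.
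\end{proof}

Since $K$ has a non-trivial valuation, it is not algebraic over a finite field, and so $K^{\times}$ has infinite rank. The condition on the rank of $U$ can therefore always be met by enlarging $U$.

\begin{definition}
For a finite subset $\Phi$ of $K$, set:
$$\V(\Phi):=\{v\in\V \mid v(f)>0 \text{ for all } f\in\Phi\}.$$
A \emph{tube} is a finite union of sets of this form. The \emph{support} of a tuple $(\theta_1,\dots,\theta_q)$ of elements of $K^{\times}$ is the set of $v\in\V$ such that $\theta_i\not\equiv_v 1$ for every $i$.
\end{definition}

Finite unions and finite intersections of tubes are tubes. We will speak of the support of a symbol $\{\theta_1,\dots,\theta_q\}$, although it depends on the chosen entries.

\subsection{Two ways of breaking up a symbol}

The support of $\{1-y_1,\dots,1-y_q\}$ lies in the cone defined by $v(y_1)\leq 0,\dots,v(y_q)\leq 0$. The first lemma allows us to make such cones narrow. The use of toric subdivisions for this purpose goes back to Bloch's moving lemma (\cite{bloch}).

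\begin{lemma}\label{cones}
Let $a_1,\dots,a_q\in K^{\times}$ be multiplicatively independent, let $G$ be the group generated by $-a_1,\dots,-a_q$ and let $\Psi$ be a finite subset of $G_{\Q}$. Then $\{a_1,\dots,a_q\}$ is a finite sum of terms
$$\pm\{1-y_1,\dots,1-y_q\},$$
where each $(y_1,\dots,y_q)$ is a basis of $G$ with the following property: the coordinates of any given element of $\Psi$ in this basis are either all non-negative or all non-positive.
\end{lemma}

\begin{proof}
If $y=-a$, then $a=(1-y)/(1-y^{-1})$. This settles the case $\Psi=\emptyset$.

Now let $y,y'\in K\setminus\{0,1\}$ be distinct, and set $f=1-y$ and $g=1-y'$. Expanding the relation $\{f/g,(g-f)/g\}=0$ and using $\{g,g\}=\{-1,g\}$, we get $\{f,g\}=\{f-g,g\}+\{f,g-f\}$. Since $1-y/y'=(f-g)/(1-g)$ and $1-y'/y=(g-f)/(1-f)$, this reads:
\begin{equation}\label{subdiv}
\{1-y,1-y'\}=\{1-y/y',1-y'\}+\{1-y,1-y'/y\}.
\end{equation}
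If we apply (\ref{subdiv}) to two members of a basis of $G$, we obtain two new bases. The corresponding coordinates $(c,c')$ of an element of $G_{\Q}$ become $(c,c+c')$ in the first one and $(c+c',c')$ in the second one. In particular, an element whose coordinates have constant sign keeps this property, and we may treat the elements of $\Psi$ one at a time.

Take one of them. We may assume that it belongs to $G$. If its largest coordinate $c$ is positive and its smallest coordinate $c'$ is negative, apply (\ref{subdiv}) to the corresponding members of the basis. In both new bases, one occurrence of $c$ or of $c'$ is replaced by $c+c'$, which lies strictly between them. So either the difference between the largest and the smallest coordinate decreases, or it is unchanged and the number of extremal coordinates decreases. The process therefore stops.
\end{proof}

The second lemma cuts a cone into boxes.

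\begin{lemma}\label{cut}
Let $y\in K\setminus\{0,1\}$ and $t\in\m\setminus\{0\}$. Let $0<\rho_1<\dots<\rho_s$ be rational numbers such that $yt^{\rho_l}\neq 1$ in $(K^{\times})_{\Q}$ for each $l$. Set $\rho_{-1}=\rho_0=0$ and $\rho_{s+1}=+\infty$. There is a factorization $1-y=\theta_0\cdots\theta_s$ in $K^{\times}$ such that every $v$ in the support of $\theta_l$ satisfies:
$$\rho_{l-1}v(t)\leq -v(y)\leq \rho_{l+1}v(t).$$
\end{lemma}

Note that the condition on the $\rho_l$ excludes at most one rational number.

\begin{proof}
Set $c=1-y$. Let $M$ be a common denominator of the $\rho_l$ such that $M(\rho_l-\rho_{l-1})>\rho_{l-1}$ for $1\leq l\leq s$. For these $l$, define:
$$g_l:=y^Mt^{M\rho_l},\qquad \psi_l:=\frac{1+cg_l}{1+g_l}.$$
By the assumption on $\rho_l$, the numerator and the denominator are non-zero for $M$ large. Let $v\in\V$.
\begin{itemize}
\item[$\bullet$] If $-v(y)\leq\rho_{l-1}v(t)$, then $v(g_l)\geq M(\rho_l-\rho_{l-1})v(t)$ and $v(c)\geq-\rho_{l-1}v(t)$. Hence $v(g_l)>0$, $v(cg_l)>0$ and $\psi_l\equiv_v 1$.
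\item[$\bullet$] If $-v(y)>\rho_lv(t)$, then $v(g_l)<0$ and $v(c)<0$. Hence $\psi_l\equiv_v c$.
\end{itemize}
Set $\psi_0=c$ and $\psi_{s+1}=1$, and note that $\psi_0\equiv_v 1$ when $v(y)>0$. The elements $\theta_l:=\psi_l/\psi_{l+1}$ have the required properties.
\end{proof}

\subsection{A decomposition theorem}

\begin{definition}\label{defsmall}
Let $\Phi_1,\dots,\Phi_r$ be finite subsets of $K^{\times}$ such that $\V=\V(\Phi_1)\cup\dots\cup\V(\Phi_r)$. A subset of $\V$ is \emph{small} with respect to this covering if it is contained in a finite union of pairwise disjoint tubes, each of which lies in some $\V(\Phi_j)$.
\end{definition}

\begin{theorem}\label{decomp}
For every covering as in definition \ref{defsmall} and every $\nu\geq 1$, the group $\KM_{n-1}(K)/\nu$ is generated by symbols with small support.
\end{theorem}

\begin{proof}
Set $q=n-1$ and $\Phi=\Phi_1\cup\dots\cup\Phi_r$. We have to decompose a given symbol $\{a_1,\dots,a_q\}$ modulo $\nu$.\\

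\emph{Step 1: types of valuations.} Let $u_1,\dots,u_h$ be non-zero generators of an ideal $I$ with radical $\m$. Let $U\subseteq K^{\times}$ be a finitely generated group of rank at least $n$ which contains $\Phi$, the $a_i$ and the $u_j$. Lemma \ref{generic}(i), applied to $\V$ and $D=n$, provides a finite set $\mathcal{S}$. We may assume that each $S\in\mathcal{S}$ is killed by some $v\in\V$. Then no $u_j$ belongs to $S$. After replacing the $u_j$ by suitable positive powers, we may therefore assume that $u_j/u_{j'}\notin S$ for all $S\in\mathcal{S}$ and all $j\neq j'$.

For $v\in\V$, write $v(I)=\min_jv(u_j)>0$. Set $t=u_1+\dots+u_h$ if this sum is non-zero, and $t=u_1$ otherwise. We say that:
\begin{itemize}
\item[$\bullet$] $v$ has type $(S,j)$ if it vanishes on $S$ and $v(t)=v(u_j)=v(I)$;
\item[$\bullet$] $v$ has type $(S,j,j')$, where $j\neq j'$, if it vanishes on $S$ and $v(u_j)=v(u_{j'})=v(I)$.
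\end{itemize}
Every $v\in\V$ has at least one type. Let $C$ be the number of types. For a type $\sigma$, let $S_{\sigma}$ be the span of $S$ and $u_j$ in the first case, and the span of $S$ and $u_j/u_{j'}$ in the second case. Each $S_{\sigma}$ has codimension $q$ in $U_{\Q}$.

By lemma \ref{generic}(ii), we may assume that $(a_1,\dots,a_q)$ is a basis of $U_{\Q}/S_{\sigma}$ for every $\sigma$. Let $p_{\sigma}$ be the projection with kernel $S_{\sigma}$ from $U_{\Q}$ onto the span of the $a_i$.\\

\emph{Step 2: a criterion for smallness.} Let $\chi:[-\infty,+\infty]\to[0,1]$ be the map $x\mapsto\max(0,\min(1,x))$. Define:
$$\tau=(\tau_b)_{b\in\Phi}:\V\to[0,1]^{\Phi},\qquad \tau_b(v):=\chi\left([v(b):v(I)]\right),$$
and endow $\mathbb{R}^{\Phi}$ with the sup norm.

Let $v\in\V$. The radical $\mathfrak{p}$ of $I\mathcal{O}_v$ is prime, and the localization of $\mathcal{O}_v$ at $\mathfrak{p}$ is a valuation ring with maximal ideal $\mathfrak{p}$ which dominates $R$. Hence some $\Phi_j$ is contained in $\mathfrak{p}$. In other words, there is an integer $M\geq 1$ such that $Mv(b)\geq v(I)$ for all $b\in\Phi_j$. This is an open condition on $v$. By compactness, there is a real number $\delta>0$ such that:
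\begin{equation}\label{lebesgue}
\text{for each } v\in\V \text{, there is } j \text{ with } \tau_b(v)\geq\delta \text{ for all } b\in\Phi_j.
\end{equation}
Fix an integer $L>2C/\delta$. We claim that \emph{a subset of $\V$ is small if its image under $\tau$ is a union of at most $C$ sets of diameter at most $1/L$.}

Indeed, each of these sets, which we may assume non-empty, lies in the interior of a box $Q=\prod_b[\alpha_b,\beta_b]$ with rational endpoints and diameter at most $2/L$. We have $\alpha_b<1$ and $\beta_b>0$. Consider the conditions:
$$v(b)>\alpha_bv(I)\ \text{ whenever } \alpha_b\geq 0,\qquad v(b)<\beta_bv(I)\ \text{ whenever } \beta_b\leq 1.$$
They define a tube, which contains the preimage of the interior of $Q$ and is contained in $\tau^{-1}(Q)$. Group these tubes according to the connected components of the union of the boxes. We obtain pairwise disjoint tubes, and the image of each of them under $\tau$ has diameter at most $2C/L<\delta$. Take a non-empty one and apply (\ref{lebesgue}) to one of its points. For the resulting index $j$, the functions $\tau_b$ with $b\in\Phi_j$ are positive on the whole tube, which therefore lies in $\V(\Phi_j)$. This proves the claim.\\

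\emph{Step 3: the decomposition.} Let $\Psi$ consist of the elements $p_{\sigma}(b^L/u_j^l)$, for all types $\sigma$, all $b\in\Phi$, all $j$ and all $l\in\{0,\dots,L\}$. By lemma \ref{cones}, it is enough to decompose a symbol $\{1-y_1,\dots,1-y_q\}$, where $(y_1,\dots,y_q)$ is a basis of the span of the $a_i$ in which each element of $\Psi$ has coordinates of constant sign. Let $\V_{\sigma}$ be the set of valuations $v\in\V$ of type $\sigma$ such that $v(y_i)\leq 0$ for all $i$.

Suppose first that $\sigma=(S,j,j')$. Every $v\in\V_{\sigma}$ vanishes on $S_{\sigma}$, so that:
$$Lv(b)-lv(I)=v\left(p_{\sigma}(b^L/u_j^l)\right).$$
For fixed $b$ and $l$, the right-hand side is either non-negative on all of $\V_{\sigma}$ or non-positive on all of $\V_{\sigma}$. Hence no number $l/L$ lies strictly between two values of $\tau_b$ on $\V_{\sigma}$. It follows that $\tau(\V_{\sigma})$ has diameter at most $1/L$.

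Suppose now that $\sigma=(S,j)$. For $b\in\Phi$, write $b=u_j^{c_0}y_1^{c_1}\cdots y_q^{c_q}$ in $U_{\Q}/S$. The numbers $c_1,\dots,c_q$ are the coordinates of $p_{\sigma}(b)$, so they have constant sign. For $v\in\V_{\sigma}$, set $\eta_i(v)=[-v(y_i):v(t)]\in[0,+\infty]$. Since $v(t)=v(u_j)=v(I)$, we have:
$$\tau_b(v)=\chi\Big(c_0-\sum_{i\geq 1,\ c_i\neq 0}c_i\,\eta_i(v)\Big).$$
Thanks to the sign condition, the right-hand side is a continuous function of $(\eta_1,\dots,\eta_q)$ on the compact space $[0,+\infty]^q$. There are only finitely many such functions. We can therefore choose rational numbers $\rho_1<\dots<\rho_s$ which satisfy the assumption of lemma \ref{cut} for each $y_i$, in such a way that all these functions vary by at most $1/L$ on each box $\prod_i[\rho_{l_i-1},\rho_{l_i+1}]$.

Now factor each $1-y_i$ as in lemma \ref{cut} and expand the symbol. Let $\Sigma$ be the support of one of the resulting terms. It is contained in the union of the $\V_{\sigma}$, and $(\eta_1,\dots,\eta_q)$ maps it into one of the above boxes. Hence $\tau(\Sigma\cap\V_{\sigma})$ has diameter at most $1/L$ for each of the $C$ types $\sigma$. By step 2, the set $\Sigma$ is small.
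\end{proof}

\section{A local-global principle for norm groups}\label{seclg}

We keep assumptions (H1) and (H2). When $P\in K[z]$ is a monic polynomial of degree $d\geq 1$, we denote by $\Phi(P)$ the set of non-zero coefficients of $P-z^{d-1}(z-1)$. By Hensel's lemma, $P$ has a root in $K_v^h$ for every $v\in\V(\Phi(P))$. The following converse is standard.

\begin{lemma}\label{root}
Let $v\in\V$ and let $E$ be a finite subextension of $K_v^h/K$. Then $E\cong K[z]/(P)$ for some monic polynomial $P$ such that $v\in\V(\Phi(P))$.
\end{lemma}

\begin{proof}
The extension $E/K$ is separable. Let $w$ be the extension of $v$ to $E$ induced by $K_v^h$. By the Chinese remainder theorem, the integral closure of $\mathcal{O}_v$ in $E$ contains an element with residue $1$ at $w$ and residue $0$ at the other extensions of $v$. Since $E_w^h=K_v^h$, its characteristic polynomial $P$ reduces to $z^{d-1}(z-1)$. In particular $P$ has a simple root, so it is the minimal polynomial of this element.
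\end{proof}

\subsection{A vanishing lemma for cup-products}

Let $\nu\geq 1$ be invertible in $R$. For $\theta\in K^{\times}$, let $(\theta)\in H^1(K,\mu_{\nu})$ be its Kummer class.

\begin{lemma}\label{cup}
Let $P_1,\dots,P_r\in K[z]$ be monic separable polynomials such that the sets $\V(\Phi(P_j))$ cover $\V$. Let $T$ be a Galois module over $K$ which is free of finite rank over $\Z/\nu\Z$, and let $\xi\in H^1(K,T)$ be a class which vanishes over each $K[z]/(P_j)$. If $(\theta_1,\dots,\theta_q)$ has small support with respect to this covering, then:
$$\xi\cup(\theta_1)\cup\dots\cup(\theta_q)=0\quad\text{in } H^{q+1}(K,T\otimes\mu_{\nu}^{\otimes q}).$$
\end{lemma}

\begin{proof}
Choose pairwise disjoint tubes $\mathcal{T}_1,\dots,\mathcal{T}_c$ which cover the support, each of them contained in some $\V(\Phi(P_j))$. Let $f_1,\dots,f_s$ be a list consisting of the $\theta_i-1$, the elements of the $\Phi(P_j)$ and the functions used to define these tubes. Let $X$ be the closure, with its reduced structure, of the image of:
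$$(f_1,\dots,f_s):\Spec K\to(\mathbb{P}^1_R)^s.$$
Denote by $\eta:\Spec K\to X$ the induced dominant morphism and by $Y$ the closed fiber of $X$ over $R$.

Each $v\in\V$ has a center on $Y$, and each point of $Y$ is such a center. Moreover, $v(f_l)>0$ if and only if $f_l$ vanishes at the center of $v$. Hence $\V(\{\theta_i-1\})$ and $\mathcal{T}_l$ are the preimages of reduced closed subschemes $Y_i$ and $Y'_l$ of $Y$. The $Y'_l$ are pairwise disjoint. If $Y_0$ denotes their union, then:
\begin{equation}\label{closedcover}
Y=Y_0\cup Y_1\cup\dots\cup Y_q.
\end{equation}

For a finite Galois module $M$, let $\mathcal{K}(M)$ be the restriction to $Y$ of the complex of étale sheaves $R\eta_*M$. Since $R$ is henselian, the proper base change theorem (\cite{sga4}, exposé XII) gives isomorphisms compatible with cup-products:
$$H^*(K,M)\cong H^*(X,R\eta_*M)\cong H^*(Y,\mathcal{K}(M)).$$
Let $Y'\subseteq Y$ be closed, and suppose that $Y'\to X$ factors through an étale morphism $X'\to X$. Then the restriction map $H^*(K,M)\to H^*(Y',\mathcal{K}(M))$ factors through $H^*(X'\times_X\Spec K,M)$. We use this twice.
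\begin{itemize}
\item[$\bullet$] Let $1\leq i\leq q$. The function $\theta_i$ is invertible near $Y_i$ and equal to $1$ on $Y_i$. The equation $z^{\nu}=\theta_i$ defines an étale $X$-scheme, which has the section $z=1$ over $Y_i$ and whose generic fiber kills $(\theta_i)$. So $(\theta_i)$ vanishes on $Y_i$.
\item[$\bullet$] Suppose that $\mathcal{T}_l\subseteq\V(\Phi(P_j))$. The coefficients of $P_j$ are regular near $Y'_l$, and $P_j$ restricts to $z^{d-1}(z-1)$ on $Y'_l$. The conditions $P_j(z)=0$ and $P_j'(z)\neq 0$ define an étale $X$-scheme, which has the section $z=1$ over $Y'_l$ and whose generic fiber kills $\xi$. So $\xi$ vanishes on each $Y'_l$, and therefore on their disjoint union $Y_0$.
\end{itemize}
Let $\jmath_i$ be the open immersion $Y\setminus Y_i\to Y$. We have shown that $\xi$ comes from $H^1(Y,\jmath_{0!}\jmath_0^*\mathcal{K}(T))$ and that $(\theta_i)$ comes from $H^1(Y,\jmath_{i!}\jmath_i^*\mathcal{K}(\mu_{\nu}))$. The cup-product thus comes from the cohomology of the derived tensor product of these $q+1$ complexes. By (\ref{closedcover}), all the stalks of this tensor product are zero.
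\end{proof}

\subsection{The local-global principle}

\begin{theorem}\label{lg}
Assume (H1) and (H2), and let $p$ be the characteristic exponent of $R/\m$. Let $Z$ be a $K$-scheme of finite type which has a zero-cycle of degree $1$ over $K_v^h$ for every $v\in\V$. Then, for $q\geq n-1$, the group $\KM_q(K)/N_q(Z/K)$ is killed by a power of $p$.
\end{theorem}

\begin{proof}
By the projection formula, we may assume that $q=n-1$. The quotient has finite exponent, since it is killed by the degree of any closed point of $Z$. So it is enough to prove that it is divisible by every integer $\nu$ prime to $p$.

For each $v\in\V$, the scheme $Z$ has a zero-cycle of degree $1$ over a finite subextension of $K_v^h/K$. By lemma \ref{root} and by compactness, there are finitely many separable extensions $E_j=K[z]/(P_j)$ over which $Z$ has a zero-cycle of degree $1$ and such that the sets $\V(\Phi(P_j))$ cover $\V$. We have $N_{E_j/K}(\KM_q(E_j))\subseteq N_q(Z/K)$.

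Let $\Pi$ be the permutation $\Z/\nu\Z$-module on the set of geometric points of $\coprod_j\Spec E_j$. Define $T$ by the augmentation sequence:
$$0\to T\to\Pi\to\Z/\nu\Z\to 0,$$
and let $\xi\in H^1(K,T)$ be the coboundary of $1$. The sequence splits over each $E_j$, so that $\xi$ vanishes there. After twisting, Shapiro's lemma gives an exact sequence:
$$\bigoplus_jH^q(E_j,\mu_{\nu}^{\otimes q})\xrightarrow{\mathrm{cores}}H^q(K,\mu_{\nu}^{\otimes q})\xrightarrow{\xi\,\cup\,-}H^{q+1}(K,T\otimes\mu_{\nu}^{\otimes q}).$$
By the Bloch-Kato conjecture, the first map is identified with the norm map $\bigoplus_j\KM_q(E_j)/\nu\to\KM_q(K)/\nu$. By theorem \ref{decomp} and lemma \ref{cup}, the second map is zero. The norm map is therefore surjective modulo $\nu$.
\end{proof}

\begin{remark}
The theorem fails for $n=2$ and $q=0$. Let $K$ be the function field of the Tate curve with period $t^3$ over $\mathbb{C}((t))$. The special fiber of its minimal regular model is a triangle. The connected double cover of this triangle extends to an étale cover of the model, and so defines a quadratic extension $E/K$ which embeds in $K_v^h$ for every $v\in\V$. But $\Spec E$ has no zero-cycle of degree $1$.
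\end{remark}

\section{The properties of Kato and Kuzumaki}\label{seckk}

\subsection{An abstract theorem}

\begin{definition}\label{level}
Let $K$ be a field of characteristic $0$. A $K$-scheme of finite type $Z$ has \emph{level at most $i$} if it has a model $\mathcal{Z}$ of finite type over a finitely generated $\Q$-subalgebra $B$ of $K$ with the following property: for every field $M_0$ of transcendence degree at most $i$ over an algebraically closed field and every morphism $B\to M_0$, the scheme $\mathcal{Z}\otimes_BM_0$ has an $M_0$-point.
\end{definition}

\begin{example}\label{exlevel}~
\begin{itemize}
\item[(i)] A hypersurface of degree $d$ in $\mathbb{P}^s_K$ with $d^i\leq s$ has level at most $i$, by the theorem of Tsen and Lang (\cite{lang}).
\item[(ii)] A smooth projective rationally connected variety has level at most $1$. Indeed, it has a smooth projective model with rationally connected fibers (\cite{kollar}, IV.3.11), and one applies the theorem of Graber, Harris and Starr (\cite{ghs}).
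\end{itemize}
\end{example}

\begin{theorem}\label{abs}
Let $R$, $K$ and $n$ satisfy (H1) and (H2). Suppose that $R$ contains an algebraically closed field $k_0$ of characteristic $0$, and let $D$ be an integer such that:
\begin{itemize}
\item[(H3)] Every valuation of $K$ which is trivial on $k_0$ and positive on $\m$ has rational rank at most $D$.
\end{itemize}
Let $i$ and $q$ be non-negative integers with $i+q\geq D$ and $q\geq n-1$. Then $N_q(Z/K)=\KM_q(K)$ for every $K$-scheme $Z$ of level at most $i$.
\end{theorem}

For function fields of complex varieties, Izquierdo (\cite{izq}) adjoins to $K$ the algebraic closure of the field generated by the entries of a symbol, and then applies the theorem of Tsen and Lang. We start in the same way. Our field may have infinite transcendence degree over $k_0$, so this only produces local points, and only after the entries have been put in general position. Two lemmas are needed for this.\\

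If $M$ is a valued field, we write $\m_M$ for the maximal ideal of its valuation ring. The first lemma says that local solubility depends on finitely many leading terms. Its proof is close to arguments of Denef (\cite{denef}).

\begin{lemma}\label{leading}
Let $Z$, $B$ and $\mathcal{Z}$ be as in definition \ref{level}. There is a finite subset $\Theta$ of $K^{\times}$ with the following property. Let $M\supseteq K$ be a henselian valued field of residue characteristic $0$, and let $M_0$ be a henselian valued subfield of $M$, of transcendence degree at most $i$ over an algebraically closed field. If $\Theta\subseteq M_0^{\times}\cdot(1+\m_M)$, then $Z(M)\neq\emptyset$.
\end{lemma}

\begin{proof}
Write $B=\Q[b]$ with $b=(b_1,\dots,b_s)$. Consider the following property of a tuple $b'\in M^s$: the assignment $b\mapsto b'$ defines a morphism $B\to M$, and the corresponding fiber of $\mathcal{Z}$ has an $M$-point. It is expressed by a formula in the language of rings. Now, henselian fields of residue characteristic $0$ eliminate quantifiers relative to leading terms (\cite{basarab}; see also \cite{flenner}). This means that there are polynomials $F_1,\dots,F_r\in\Z[T_1,\dots,T_s]$, independent of $M$, such that in each $M$ the truth of the formula depends only on the classes of the $F_j(b')$ in $\{0\}\cup M^{\times}/(1+\m_M)$.

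Let $H$ be the set of non-zero elements among the $b_l$ and the $F_j(b)$. By Hironaka's theorem, the fraction field of $B$ has a smooth projective model over $\Q$ on which the divisors of the elements of $H$ are supported on a strict normal crossings divisor. Cover this model by finitely many affine open subsets $\Spec A$, each with étale coordinates $\pi_1,\dots,\pi_g\in A$ such that $H\subseteq A^{\times}\pi_1^{\Z}\cdots\pi_g^{\Z}$. Let $\Theta$ consist of all these coordinates, together with a finite set of non-zero generators of each $\Q$-algebra $A$.

Let $M$ and $M_0$ be as in the statement. By properness, one of the rings $A$ is contained in the valuation ring of $M$. Its image in the residue field of $M$ lies in the residue field of $M_0$. Choose $\pi'_l\in M_0$ with $\pi'_l/\pi_l\in 1+\m_M$. Since $A$ is étale over $\Q[\pi_1,\dots,\pi_g]$ and $M_0$ is henselian, there is a morphism $\varphi$ from $A$ to the valuation ring of $M_0$ which sends $\pi_l$ to $\pi'_l$ and is congruent to the inclusion modulo $\m_M$. It extends to $A[1/(\pi_1\cdots\pi_g)]\supseteq B$, and $\varphi(f)/f\in 1+\m_M$ for all $f\in H$. Hence $F_j(b)$ and $F_j(\varphi(b))$ have the same class for every $j$. By definition \ref{level}, the formula holds for $\varphi(b)$. So it holds for $b$.
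\end{proof}

\begin{lemma}\label{alg}
Keep the assumptions of theorem \ref{abs}. Let $\Theta$ be a finite subset of $K^{\times}$, let $a_1,\dots,a_D\in K^{\times}$ and let $\nu\geq 1$. There are elements $y_l\in a_l(K^{\times})^{\nu}$, for $1\leq l\leq D$, with the following property. Let $M\supseteq K$ be a henselian valued field whose valuation ring dominates $R$, and let $M_0$ be the algebraic closure of $k_0(y_1,\dots,y_D)$ in $M$. Then $\Theta\subseteq M_0^{\times}\cdot(1+\m_M)$.
\end{lemma}

\begin{proof}
Let $\V^+$ be the set of valuations considered in (H3). It is compact and contains $\V$. Let $U$ be a finitely generated group of rank at least $D$ containing $\Theta$ and the $a_l$. By both parts of lemma \ref{generic}, we can choose $y_l\in a_lU^{\nu}$ such that:
\begin{equation}\label{span}
v'(U)\subseteq\Q\,v'(y_1)+\dots+\Q\,v'(y_D)\quad\text{for every } v'\in\V^+.
\end{equation}
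Let $v\in\V$ be induced by $M$, and let $\kappa_0\subseteq\kappa(v)$ be the residue field of $k_0(y_1,\dots,y_D)$. Take $f\in\Theta$. By (\ref{span}), we can write $f^r=y^{\beta}u$, where $r\geq 1$, $y^{\beta}$ is a Laurent monomial in the $y_l$, and $u\in U$ satisfies $v(u)=0$.

We claim that the residue $\bar u$ is algebraic over $\kappa_0$. If not, there is a valuation $w$ of $\kappa(v)$, trivial on $\kappa_0$, with $w(\bar u)>0$. The composite $v'$ of $v$ and $w$ belongs to $\V^+$, and $v'(u)>0$. By (\ref{span}), we have $r'v'(u)=v'(y^{\gamma})$ for some $r'\geq 1$ and some monomial $y^{\gamma}$. Then $v(y^{\gamma})=r'v(u)=0$. The residue of $y^{\gamma}$ lies in $\kappa_0$, so that $v'(y^{\gamma})=0$. This is a contradiction.

Since the residue characteristic is $0$, Hensel's lemma shows that $\bar u$ lifts to some $u_0\in M_0$, and that $u/u_0=\varepsilon^r$ for some $\varepsilon\in 1+\m_M$. Then $(f/\varepsilon)^r=y^{\beta}u_0$ belongs to $M_0$, and hence so does $f/\varepsilon$.
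\end{proof}

\begin{proof}[Proof of theorem \ref{abs}]
The scheme $Z$ is non-empty. Let $\nu$ be the degree of one of its closed points, so that $\nu\KM_q(K)\subseteq N_q(Z/K)$. Take a symbol $\{a_1,\dots,a_q\}$ and set $q'=\min(q,D)$. If $q<D$, put $a_l=1$ for $q<l\leq D$. Let $\Theta$ be given by lemma \ref{leading} and $y_1,\dots,y_D$ by lemma \ref{alg}. It is enough to prove that $N_q(Z/K)$ contains:
$$\alpha:=\{y_1,\dots,y_{q'},a_{q'+1},\dots,a_q\}.$$
Set $F=k_0(y_1,\dots,y_{q'})$. Let $\overline F$ be its algebraic closure inside an algebraic closure of $K$, and let $K_{\infty}=K\overline F$.

Let $M$ be the henselization of $K_{\infty}$ at a valuation dominating $R$, and let $M_0$ be the algebraic closure of $k_0(y_1,\dots,y_D)$ in $M$. The field $M_0$ is henselian, it contains $\overline F$, and its transcendence degree over $\overline F$ is at most $D-q'\leq i$. Lemmas \ref{leading} and \ref{alg} show that $Z(M)\neq\emptyset$.

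Now apply lemma \ref{root} and compactness to the field $K_{\infty}$. We get finitely many monic polynomials $P_j\in K_{\infty}[z]$ such that $Z$ has a point over each $K_{\infty}[z]/(P_j)$, and such that every valuation of $K_{\infty}$ dominating $R$ is positive on some $\Phi(P_j)$. These polynomials and these points are defined over $K'=KF'$, for some finite Galois extension $F'/F$. Every valuation $v$ of $K'$ dominating $R$ extends to $K_{\infty}$. Hence some $P_j$ has a root in $(K')_v^h$, and $Z$ has a point over $(K')_v^h$. Theorem \ref{lg}, applied to $K'$, gives $N_q(Z_{K'}/K')=\KM_q(K')$. Consequently:
\begin{equation}\label{incl}
N_{K'/K}(\KM_q(K'))\subseteq N_q(Z/K).
\end{equation}

Finally, $F$ has cohomological dimension at most $q'$. The corestriction map $H^{q'}(F',\mu_{\nu}^{\otimes q'})\to H^{q'}(F,\mu_{\nu}^{\otimes q'})$ is therefore surjective. By the Bloch-Kato conjecture, the symbol $\{y_1,\dots,y_{q'}\}$ is a norm from $F'$ modulo $\nu$. The $K$-algebra $K\otimes_FF'$ is a product of copies of $K'$. By the compatibility of norms with base change and by the projection formula, $\alpha$ belongs to $N_{K'/K}(\KM_q(K'))+\nu\KM_q(K)$. We conclude by (\ref{incl}).
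\end{proof}

\subsection{Applications}

The following observation allows us to check assumption (H3).

\begin{lemma}\label{rank}
Let $A$ be a noetherian local domain with maximal ideal $\mathfrak{n}$ and residue field $k$. Let $K$ be an extension of transcendence degree $e$ of its fraction field, and let $v'$ be a valuation of $K$ which is positive on $\mathfrak{n}$. Then $v'$ is the composite of a valuation $v$ dominating $A$ and of a valuation $w$ of $\kappa(v)$, and:
$$\rr(v')\leq\dim A+e+\rr(w|_k).$$
\end{lemma}

\begin{proof}
The ring $\mathcal{O}$ generated by $A$ and $\mathcal{O}_{v'}$ is the ring of a coarsening $v$ of $v'$. The ideal $\mathfrak{n}\mathcal{O}=\mathfrak{n}\mathcal{O}_{v'}$ does not contain $1$, so $v$ dominates $A$. We have $\rr(v')=\rr(v)+\rr(w)$ and $\rr(w)\leq\rr(w|_k)+\mathrm{trdeg}(\kappa(v)/k)$. It remains to use (\ref{abhineq}).
\end{proof}

\subsubsection{Henselian local domains}

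\begin{theorem}\label{thloc}
Let $R$ be a noetherian henselian local domain which is not a field. Assume that its residue field $k$ has finite transcendence degree $m$ over an algebraically closed field $k_0$ of characteristic $0$. Let $K$ be an extension of finite transcendence degree $e$ of the fraction field of $R$, and set $n=\dim R+e$.
\begin{itemize}
\item[(i)] The field $K$ has property $C_i^q$ whenever $i+q\geq n+m$ and $q\geq n-1$.
\item[(ii)] One has $N_{n+m-1}(Z/K)=\KM_{n+m-1}(K)$ for every smooth projective rationally connected $K$-variety $Z$.
\end{itemize}
\end{theorem}

\begin{proof}
Assumptions (H1) and (H2) hold by remark \ref{abh}. Since $R$ is henselian with residue characteristic $0$, the field $k_0$ lifts to a subfield of $R$. A valuation of $k$ which is trivial on $k_0$ has rational rank at most $m$. So (H3) holds with $D=n+m$, by lemma \ref{rank}. The same is true for every finite extension of $K$. Both assertions now follow from theorem \ref{abs} and example \ref{exlevel}.
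\end{proof}

Theorem \ref{B} is the case $R=k[[x_1,\dots,x_n]]$ and $m=e=0$.

\begin{remark}\label{sharp}
For $n\geq 2$, the field $K=k((x_1,\dots,x_n))$ is not $C_1^{n-2}$. Let $Z$ be the conic $X_0^2=x_1X_1^2+x_2X_2^2$. By the projection formula, multiplication by $\{x_1,x_2\}$ maps $N_{n-2}(Z/K)$ to zero in $\KM_n(K)/2$. But $\{x_1,\dots,x_n\}$ is non-zero modulo $2$, as one sees by taking successive residues. Hence $\{x_3,\dots,x_n\}\notin N_{n-2}(Z/K)$.
\end{remark}

\subsubsection{Towers of Laurent series fields in several variables}

\begin{theorem}\label{thtower}
Let $k_0=K_0\subseteq K_1\subseteq\dots\subseteq K_r=K$ be fields, with $k_0$ algebraically closed of characteristic $0$. Assume that each $K_j$ is either an extension of finite transcendence degree $d_j$ of $K_{j-1}$, or the Laurent series field in $d_j\geq 1$ variables over $K_{j-1}$, and that the second case occurs at least once. Set $D=d_1+\dots+d_r$. Then $K$ has property $C_1^{D-1}$, and $N_{D-1}(Z/K)=\KM_{D-1}(K)$ for every smooth projective rationally connected $K$-variety $Z$.
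\end{theorem}

When the second case does not occur, one is in the situation of \cite{izq}.

\begin{proof}
We construct by induction henselian local rings $R_j$, with $k_0\subseteq R_j\subseteq K_j$, such that the maximal ideal $\m_j$ of $R_j$ is the radical of a finitely generated ideal and such that (H3) holds for $R_j\subseteq K_j$ with the bound $d_1+\dots+d_j$. Set $R_0=k_0$. In the first case, we can take $R_j=R_{j-1}$.

In the second case, let $A=K_{j-1}[[x_1,\dots,x_{d_j}]]$, let $\mathfrak{n}$ be its maximal ideal, and set $R_j=R_{j-1}+\mathfrak{n}$. This is a local ring with maximal ideal $\m_j=\m_{j-1}+\mathfrak{n}$. It is henselian: a simple root modulo $\m_j$ of a monic polynomial lifts first to $R_j/\mathfrak{n}=R_{j-1}$ and then to $A$, and the lift lies in $R_j$. Since $\mathfrak{n}^2\subseteq(x_1,\dots,x_{d_j})R_j$, the ideal $\m_j$ is the radical of a finitely generated ideal. Finally, let $v'$ be a valuation of $K_j$ which is trivial on $k_0$ and positive on $\m_j$. Lemma \ref{rank} gives:
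$$\rr(v')\leq d_j+\rr(v'|_{K_{j-1}})\leq d_1+\dots+d_j.$$

The ring $R=R_r$ is not a field. Assumptions (H1), (H2) and (H3) hold with $n=D$, for $K$ and for its finite extensions. We conclude by theorem \ref{abs} and example \ref{exlevel}.
\end{proof}

\end{document}
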